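\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tN}{\widetilde{N}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
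\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\title{Interpolation for K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

For the three kinds of complete intersection K3 surface, linear algebra tells us how many general points the surface can be made to contain:
\begin{itemize}
\item A quartic in $\P^3$ passes through $34$.
\item An intersection of a quadric and a cubic in $\P^4$ passes through $14$.
\item An intersection of three quadrics in $\P^5$ passes through $18$.
\end{itemize}

These surfaces begin an infinite series. For $g\geq 3$, a {\sl K3 surface of genus $g$} is a smooth nondegenerate K3 surface $S\subset\P^g$ of degree $2g-2$ with primitive hyperplane class. Such surfaces are parametrized by a smooth irreducible open subset $\HH_g$ of the Hilbert scheme, of dimension $g^2+2g+19$ \cite[Chapters 5 and 6]{Huy}. A point imposes $g-2$ conditions, so the number of general points on $S$ is at most
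\[
n(g)=\left\lfloor\frac{g^2+2g+19}{g-2}\right\rfloor=g+4+\left\lfloor\frac{27}{g-2}\right\rfloor .
\]

\begin{problem}\label{problem:main}
Find the largest number of general points that lie on a K3 surface of genus $g$. More generally, decide which collections of general linear spaces such a surface can meet.
\end{problem}

The parameter count cannot always be trusted, since $n(4)=21$. The same problem for canonical curves was solved by Stevens, who found that they pass through the expected number of points except in genus $4$ and $6$ \cite{Ste89}, \cite[Chapter 13]{Ste03}. We solve Problem~\ref{problem:main} in every genus, and meet the same two exceptions.

\begin{theorem}\label{theorem:main}
Let $g\geq 3$.
\begin{enumerate}
\item The largest number of general points of $\P^g$ lying on a K3 surface of genus $g$ is $n(g)$, except that it is $14$ for $g=4$ and $15$ for $g=6$.
\item Suppose $g\neq 4,6$. Let $\Lambda_1,\dots,\Lambda_n\subset\P^g$ be general linear spaces, with $\dim\Lambda_i=g-2-c_i$ and $1\leq c_i\leq g-2$. Some K3 surface of genus $g$ meets every $\Lambda_i$ if and only if $\sum c_i\leq g^2+2g+19$.
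\end{enumerate}
\end{theorem}

The numbers in the first part are as follows.
\[
\begin{array}{c|cccccccccccc}
g&3&4&5&6&7&8&9&10&11&12\text{--}15&16\text{--}29&\geq 30\\ \hline
\text{points}&34&14&18&15&16&16&16&17&18&g+6&g+5&g+4
\end{array}
\]
In particular, a finite, nonzero number of K3 surfaces of genus $11$ pass through $18$ general points, and likewise in genus $29$ through $34$ general points. In these two cases all $19$ moduli of the surface are needed.

The proof has three steps. In \S\ref{sec:linear} we reduce the theorem to a maximal rank statement for sections of the normal bundle. We also recall the theory of association, in the one case we need.

A general K3 surface of large genus has no usable equations, so the second step is to replace it by the tangent developable $X$ of a rational normal curve $C$. This surface has cusps along $C$, but it is irreducible and carries an action of $\SL_2$. In \S\ref{sec:developable} we describe its normal bundle, and show that $X$ is a smooth point of the Hilbert scheme lying in the closure of $\HH_g$.

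In the third step, which occupies \S\ref{sec:limits}, the points slide toward $C$. The evaluation map has several limits, depending on how it is rescaled, and three of them together cover all cases. In the delicate cases, association turns the limit into a small question about the action of $\slt$ on binary forms, which can be answered by hand. We collect the results in \S\ref{sec:finishing}, and list some open questions in \S\ref{sec:questions}.

\subsection{Relation to earlier work}
Interpolation for Brill--Noether curves was settled by Larson and Vogt \cite{LV}, following work of Atanasov, Larson and Yang \cite{ALY}. In higher dimension, the known cases include varieties of minimal degree \cite{Cob,EP,Cos,Lan}, del Pezzo surfaces \cite{LP}, and quadratic Veronese varieties of odd dimension \cite{Sha}. These varieties are all rational. The use of association for such problems goes back to Coble \cite{Cob}, and was developed in \cite{EP,LP}.

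We know of no earlier treatment of K3 surfaces other than complete intersections, but one bound follows from the literature. A surface scroll in $\P^g$ passes through $g+4$ general points \cite{EP,Cos}, and Gallego and Purnaprajna showed that a double structure on it is a limit of K3 surfaces of genus $g$ \cite{GP}. This gives Theorem~\ref{theorem:main}(1) for $g\geq 30$, and falls short of it for every smaller $g$.

The tangent developable has long served as a stand-in for a K3 surface in work on Green's conjecture. The idea is due to O'Grady and to Buchweitz and Schreyer; see \cite{Eis,AFPRW}, where the equations of $X$ are also discussed. We prove what we need about $X$ from scratch.

\subsection{Notation and conventions}
We work over $\CC$, and projective spaces parametrize lines. We write $V_m=H^0(\P^1,\O(m))$ for the irreducible representation of $\SL_2$ of dimension $m+1$. Its elements are viewed either as binary forms of degree $m$ in $x,z$, or as polynomials of degree at most $m$ in one variable. Over $\Aff^1\subset\P^1$ we always trivialize $\O(m)$ by a translation-invariant frame, so that its global sections are these polynomials.

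An $\SL_2$-equivariant bundle on $\P^1$ is determined by its fiber at $0$, as a representation of the stabilizer of $0$. If the nilpotent generator of the stabilizer acts on the fiber as one Jordan block of size $k+1$, the bundle is $V_k\otimes\O(e)$ for some $e$.

\section{The linear problem}\label{sec:linear}

\subsection{Association}
Let $\Gamma=\{u_1,\dots,u_n\}$ be a set of distinct points of $\Aff^1$, and put $\gamma(t)=\prod(t-u_i)$. The {\sl associated space} of a subspace of $\CC^\Gamma$ is its annihilator. For the values of a complete linear series on a curve, Goppa identified the associated space as the values of another linear series; see \cite{EP}. On the line the statement is this.

\begin{lemma}[Goppa]\label{lemma:goppa}
For $0\leq m\leq n-2$, the formula
\[
\langle v,f\rangle=\sum_{i=1}^n\frac{v_if(u_i)}{\gamma'(u_i)}
\]
defines a perfect pairing between $\CC^\Gamma/V_m$ and $V_{n-m-2}$.
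\end{lemma}

\begin{proof}
If $v$ is the vector of values of $h\in V_m$, the sum is the total residue of $hf\,dt/\gamma$, which has no pole at infinity. So it vanishes. A nonzero $f$ cannot vanish on all of $\Gamma$, and both spaces have dimension $n-m-1$.
\end{proof}

Using $\gamma$ to identify $\O(-\Gamma)$ with $\O(-n)$, we have $\CC^\Gamma/V_m=H^1(\O(m-n))$. The pairing is then Serre duality. In particular, it is $\SL_2$-invariant.

\subsection{From incidence conditions to the normal bundle}
Let $Y\subset\P^g$ be an integral local complete intersection with normal bundle $N_Y$. We write
\[
\ev_n\colon H^0(Y,N_Y)\longrightarrow\bigoplus_{i=1}^n N_Y|_{p_i}
\]
for evaluation at $n$ general points of $Y$. Surjectivity passes from $n$ to all smaller values, and injectivity to all larger values. The following reduction is standard; compare \cite{ALY} and \cite[Theorem A.7]{LP}.

\begin{proposition}\label{prop:reduction}
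Let $S\in\HH_g$. If $\ev_n$ is surjective for $S$, then $n$ general points lie on a member of $\HH_g$. If $\ev_n$ has maximal rank for every $n$, then the conclusion of Theorem~\ref{theorem:main}(2) holds.
\end{proposition}

\begin{proof}
Let $\mathbb{G}$ be the product of the Grassmannians containing the $\Lambda_i$, and let $\mathcal{Z}$ parametrize tuples $(S,(p_i),(\Lambda_i))$ with $p_i\in S\cap\Lambda_i$. It is smooth and irreducible of dimension $\dim\HH_g-\sum c_i+\dim\mathbb{G}$. Hence $\mathcal{Z}\to\mathbb{G}$ can dominate only if $\sum c_i\leq\dim\HH_g$.

Given first-order motions of $S$ and $\Lambda_i$, the point $p_i$ can follow both exactly when they agree in
\[
G_i=T_{p_i}\P^g/(T_{p_i}S+T_{p_i}\Lambda_i).
\]
So $\mathcal{Z}\to\mathbb{G}$ is dominant once $H^0(N_S)\to\bigoplus G_i$ is surjective at one point of $\mathcal{Z}$. When all $\Lambda_i$ are points, this proves the first assertion.

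For the second, suppose $\sum c_i\leq\dim\HH_g=h^0(N_S)$. Rado's theorem \cite{Rad} says that a list of subspaces has linearly independent representatives if every $j$ of them span a space of dimension at least $j$. Apply it to the images of the $N_S^\vee|_{p_i}$ in $H^0(N_S)^*$, with the $i$th image listed $c_i$ times. The images indexed by a set $J$ span a space of dimension
\[
\min\{h^0(N_S),(g-2)|J|\}\geq\sum_{i\in J}c_i,
\]
so the hypothesis holds. We obtain quotients $N_S|_{p_i}\to G_i$ of dimension $c_i$ such that $H^0(N_S)\to\bigoplus G_i$ is surjective. Choose $\Lambda_i$ through $p_i$ so that its tangent space maps isomorphically to the kernel of the $i$th quotient.
\end{proof}

\section{The tangent developable}\label{sec:developable}

Throughout this section and the next, $g\geq 6$. Put $\P^g=\P V_g^*$, and let $\delta_y,\delta_y',\dots\in V_g^*$ be evaluation at $y$ and its successive derivatives. The points $[\delta_y]$ trace out a rational normal curve $C\cong\P^1$. Let $X$ be the union of its tangent lines.

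Let $\FF_k\subset V_g^*\otimes\O_{\P^1}$ be the osculating bundle, with fiber spanned by $\delta_y,\dots,\delta_y^{(k-1)}$. Its annihilator consists of the polynomials vanishing to order $k$ at $y$. Therefore
\begin{equation}\label{eq:osculating}
V_g^*/\FF_k\cong V_{g-k}^*\otimes\O(k),\qquad (\FF_{k+1}/\FF_k)(g)\cong\O(2k).
\end{equation}
Set $\tX=\P\FF_2$, with its maps $\pi\colon\tX\to\P^1$ and $\nu\colon\tX\to X$, and let $\Delta=\P\FF_1$. We identify $\Delta$ with $C$. If points of $\P^g$ are viewed as binary forms, then $\tX=\P^1\times\P^1$, the map $\nu$ sends a pair of linear forms $(\alpha,\beta)$ to $\alpha^{g-1}\beta$, and $\Delta$ is the diagonal. Thus $L=\nu^*\O(1)$ has bidegree $(g-1,1)$. We put
\[
E_k=L\otimes\pi^*(V_g^*/\FF_k),\qquad\text{so that}\quad E_k|_\Delta=V_{g-k}^*\otimes\O(g+k).
\]

\subsection{Equations}
Use the coordinates $(y,\tau)\mapsto\delta_y+\tau\delta_y'$ on $\tX$, in which $\Delta$ is $\tau=0$. The chart $U=\{\lambda:\lambda(1)=1\}$ of $\P^g$ has coordinates $m_i=\lambda(t^i)$ for $1\leq i\leq g$. It also has coordinates
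\[
u=m_1,\qquad \mu_i=\lambda\big((t-u)^i\big)\quad(2\leq i\leq g).
\]
On $X$ these become $u=y+\tau$ and $\mu_i=(1-i)(-\tau)^i$. Hence
\begin{equation}\label{eq:cusp}
X\cap U=\Aff^1_u\times\Spec\CC[\tau^2,\tau^3].
\end{equation}
Its ideal $I$ is generated by $f_*=\mu_3^2+4\mu_2^3$ together with $f_4,\dots,f_g$, where $f_i$ is $\mu_i$ minus a scalar multiple of a monomial in $\mu_2,\mu_3$. The translates of $U$ cover $X$. So $X$ is an integral local complete intersection, smooth away from $C$. Its normalization is $\nu$, and its conductor is
\begin{equation}\label{eq:conductor}
\II_{C/X}=\nu_*\O_{\tX}(-2\Delta).
\end{equation}
We write $N=N_X$ and $\tN=\nu^*N$.

For a symmetric polynomial $M(s,t)\in\Sym^2V_{g-4}$, define a quadric
\[
q_M(\lambda)=(\lambda\otimes\lambda)\big((s-t)^4M(s,t)\big).
\]
The map $M\mapsto q_M$ is equivariant. Each $q_M$ vanishes on $X$, because for $\lambda\in X$ the functional $\lambda\otimes\lambda$ takes at most two derivatives at a point with $s=t$. Let $q_0$, $q_*$ and $q_j$ $(1\leq j\leq g-4)$ correspond to $M=1$, $st$ and $s^j+t^j$. Let $\mm$ be the maximal ideal of the point $o=[\delta_0]$.

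\begin{lemma}\label{lemma:quadrics}
The classes of $q_0,\dots,q_{g-4},q_*$ form a basis of $I/\mm I$. There is an equivariant exact sequence
\begin{equation}\label{eq:first}
0\longrightarrow V_{g-4}^*\otimes\O(g+4)\longrightarrow N|_C\xrightarrow{\ \rho\ }\O(12)\longrightarrow 0,
\end{equation}
in which $\rho$ is given at $o$ by pairing with $q_*$.
\end{lemma}

\begin{proof}
The space $I/\mm I$ has dimension $g-2$. The linear part of $q_j$ is $2m_{j+4}$, while
\[
q_*=2m_1m_5-8m_2m_4+6m_3^2
\]
has none. Give $m_i$ weight $i$. Then $I$ is generated in weights at least $4$, so no element of $\mm I$ involves the monomial $m_3^2$. Thus $q_*\notin\mm I$, and the first assertion follows.

Consider the equivariant map $(V_g^*/\FF_1)(g)=T_{\P^g}|_C\to N|_C$. At $o$, its kernel is given by $m_4=\dots=m_g=0$. So its image is $(V_g^*/\FF_4)(g)$, and its cokernel is a line bundle, dual at $o$ to the span of $q_*$. An equivariant line bundle whose fiber at $0$ has the weight of a homogeneous $M\in\Sym^2V_{g-4}$ of degree $k$ is $\O(2g-8-2k)$. Hence $q_*$ spans $\O(2g-12)\subset N^\vee|_C\otimes\O(2g)$, and the cokernel is $\O(12)$.
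\end{proof}

\subsection{The normal bundle}
The sequence \eqref{eq:first} has a companion that extends over all of $\tX$. It is here that genus $6$ first behaves differently.

\begin{proposition}\label{prop:structure}
There is an equivariant exact sequence on $\tX$
\begin{equation}\label{eq:second}
0\longrightarrow N'\longrightarrow\tN\longrightarrow E_6\longrightarrow 0,
\end{equation}
with $N'\cong\pi^*(A(-4))\otimes\O(2\Delta)$, where
\[
A=N'|_\Delta\cong
\begin{cases}
\slt\otimes\O(10)&\text{if }g\geq 7,\\
\big(V_1\otimes\O(9)\big)\oplus\O(12)&\text{if }g=6.
\end{cases}
\]
The restriction of $\rho$ to $A$ is surjective.
\end{proposition}

\begin{proof}
The tangent plane to $X$ along a tangent line of $C$ is the osculating plane. Thus $\tN=E_3$ away from $\Delta$. We compare the two bundles on the ruling $R=\{y=0\}$. Taking differentials embeds $N^\vee(1)|_R$ in the trivial bundle with fiber $\langle t^3,\dots,t^g\rangle\subset V_g$, and the embedding is an isomorphism away from $\tau=0$. The differential of $q_M$ at $\delta_0+\tau\delta_0'$ is twice the linear form
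\[
\ell_M=(t^4-4\tau t^3)\,M(0,t)+\tau t^4\,\frac{\partial M}{\partial s}(0,t).
\]
By Lemma~\ref{lemma:quadrics}, a frame for $N^\vee(1)|_R$ near $\tau=0$ is therefore
\begin{equation}\label{eq:frame}
\ell_0=t^4-4\tau t^3,\quad \ell_1=t^5-3\tau t^4,\quad \ell_*=\tau t^5,\quad
\ell_j=t^{j+4}-4\tau t^{j+3}\ \ (j\geq 2).
\end{equation}
Since $t^6=\ell_2+4\ell_*$, another frame is $\ell_0,\ell_1,\ell_*,t^6,\dots,t^g$. This one is a frame for every finite $\tau$, and it becomes a frame at $\tau=\infty$ when its first three members are divided by $\tau$. So $t^6,\dots,t^g$ span a subbundle of $N^\vee(1)|_R$ with quotient $\O(-1)^3$.

Dually, the projection $\tN\dashrightarrow E_6$ is regular and surjective on $R$, with kernel $\O(2)^3$. The group permutes the rulings transitively, so the projection has no pole along $\Delta$ and we obtain \eqref{eq:second}. The bundle $N'(-2\Delta)$ is trivial on every ruling. It is therefore the pullback of its restriction to $\Delta$, which is $A(-4)$.

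To identify $A$, note that the fiber of $A^\vee(2g)$ at $o$ is the quotient of $I/\mm I$ by $q_2+4q_*,q_3,\dots,q_{g-4}$. It has basis $q_0,q_1,q_*$. Hence $\rho|_A$ is surjective, and $A$ has a filtration with quotients $\O(8),\O(10),\O(12)$. The nilpotent generator of the stabilizer of $0$ acts on $V_{g-4}$ as $t^2\partial_t-(g-4)t$. On the fiber this gives
\[
q_0\longmapsto-(g-4)\,q_1,\qquad
q_1\longmapsto(5-g)\,q_2-2(g-4)\,q_*=2(g-6)\,q_*.
\]
There is one Jordan block if $g\geq 7$, and there are blocks of sizes $2$ and $1$ if $g=6$. Since $V_2\cong\slt$, the description of $A$ follows.
\end{proof}

Restricting \eqref{eq:second} to $\Delta$ gives
\begin{equation}\label{eq:secondC}
0\longrightarrow A\longrightarrow N|_C\longrightarrow Q\longrightarrow 0,\qquad Q=V_{g-6}^*\otimes\O(g+6).
\end{equation}

\begin{corollary}\label{cor:cohomology}
We have $H^1(N)=H^2(N)=0$, and there is an exact sequence
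\[
0\longrightarrow H^0(A(-4))\longrightarrow H^0(X,N)\longrightarrow H^0(N|_C)\longrightarrow 0.
\]
In particular $h^0(N)=g^2+2g+19$. The maps $H^0(A)\to V_{12}$ and $H^0(A(-4))\to V_8$ induced by $\rho$ are surjective.
\end{corollary}

\begin{proof}
By \eqref{eq:conductor}, $N\otimes\II_{C/X}=\nu_*(\tN(-2\Delta))$. The bundle $E_6(-2\Delta)$ is a sum of copies of $\O(-1)$ on each ruling, so it has no cohomology. Hence $H^i(N\otimes\II_{C/X})=H^i(A(-4))$. The bundles $A(-4)$, $A$ and $Q$ have no higher cohomology, and their spaces of sections have dimensions $21$, $33$ and $(g-5)(g+7)$. Finally, $A$ and $A(-4)$ are globally generated. So the last two maps are nonzero equivariant maps to irreducible representations.
\end{proof}

We write $\sigma_b$ for the section of $N$ corresponding to $b\in H^0(A(-4))$. In our coordinates, $\sigma_b$ is $\tau^2$ times a section of $N'$ whose restriction to $\Delta$ is $b$.

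\subsection{Smoothing}

\begin{theorem}\label{theorem:smoothing}
The Hilbert scheme is smooth at $[X]$, and $[X]$ lies in the closure of $\HH_g$. For every $n$, the rank of $\ev_n$ for a general $S\in\HH_g$ is at least its rank for $X$.
\end{theorem}

\begin{proof}
Smoothness holds because $X$ is a local complete intersection with $H^1(N)=0$. By Corollary~\ref{cor:cohomology}, we can choose $\sigma\in H^0(N)$ so that $\rho(\sigma)$ has $12$ simple zeros. Let $X_\epsilon$ be a one-parameter deformation with tangent vector $\sigma$.

Near a point of $C$, which we may move into $U$, eliminate $\mu_4,\dots,\mu_g$ by the implicit function theorem. The family takes the form
\[
\mu_3^2+4\mu_2^3+\epsilon\,h(u,\mu_2,\mu_3,\epsilon)=0,
\]
where $h(u,0,0,0)$ is a local expression for $\rho(\sigma)$. At a singular point of a fiber with $\epsilon\neq 0$, the equation and its partial derivatives give
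\[
h_u=0,\qquad 6h=2\mu_2h_{\mu_2}+3\mu_3h_{\mu_3}.
\]
A limit of such points as $\epsilon\to 0$ would be a multiple zero of $\rho(\sigma)$. Thus $X_\epsilon$ is smooth for small $\epsilon\neq 0$.

Since $\O(-2\Delta)=\omega_{\tX}$, equation \eqref{eq:conductor} gives $h^i(\O_X)=1,0,1$ for $i=0,1,2$. It also gives $\nu^*\omega_X=\omega_{\tX}(2\Delta)=\O_{\tX}$. So $X_\epsilon$ is connected, has $h^1(\O)=0$, and has an effective canonical divisor of degree $0$. It is therefore a K3 surface. It is nondegenerate, of degree $L^2=2g-2$.

To see that its hyperplane class is primitive, let $\Sigma\subset\P^1\times\P^1$ be the graph of the antipodal map of the sphere. It misses $\Delta$, and $L\cdot\Sigma=g-2$. As $\nu(\Sigma)$ lies in the smooth locus of $X$, it deforms to a topological $2$-cycle of degree $g-2$ on $X_\epsilon$. If the hyperplane class is divisible by $k$, then $k$ divides $g-2$. The intersection form is even, so $k^2$ divides $g-1$ as well. Hence $k=1$.

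Finally, by Corollary~\ref{cor:cohomology} the spaces $H^0(N_{X_\epsilon})$ form a vector bundle. General points of $X$ extend to sections of the family, and rank is lower semicontinuous.
\end{proof}

\section{Sliding the points to the cuspidal curve}\label{sec:limits}

We now study $\ev_n$ for $X$. We evaluate at points whose $\tau$-coordinates are $\epsilon\tau_i$, rescale the rows and columns of the resulting matrix by powers of $\epsilon$, and let $\epsilon\to 0$. The rank of the limit is a lower bound for the rank of $\ev_n$. We will often use the fact that, for a finite-dimensional space of functions on an irreducible variety, evaluation at general points has maximal rank.

\subsection{The first limit}

\begin{proposition}\label{prop:first}
For $g\geq 6$, the maps $\ev_{g+4}$ and $\ev_{g+5}$ have maximal rank.
\end{proposition}

\begin{proof}
View a section $\sigma$ of $N$ as a rational section of $E_3$. Pairing it with $(t-y)^3,\dots,(t-y)^g$ gives a vector $(\sigma^{(3)},\dots,\sigma^{(g)})$ of functions of $(y,\tau)$. Call the term of lowest order in $\tau$ of this vector the {\sl initial form} of $\sigma$. Put $\mathbf{e}=(1,0,\dots,0)$. We claim that every nonzero element of each of the following spaces is an initial form:
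\begin{equation}\label{eq:initial}
H^0(E_3|_\Delta),\qquad \tau V_4\,\mathbf{e},\qquad \tau^{-1}V_8\,\mathbf{e},\qquad \tau^{-3}V_{12}\,\mathbf{e}.
\end{equation}

An endomorphism $\phi$ of $V_g^*$ defines a vector field on $\P^g$, and hence the section $\lambda\mapsto\phi(\lambda)\bmod\FF_3$. The rule $y\mapsto\phi(\delta_y)$ identifies $\End(V_g^*)$ with $H^0(V_g^*\otimes\O(g))$. By \eqref{eq:osculating}, $H^1(\FF_k(g))=0$ for all $k$. The case $k=3$ gives the first space in \eqref{eq:initial}. The case $k=2$ shows that for each $f\in V_4$ there is a $\phi$ with $\phi(\delta_y)\equiv f(y)\delta_y''\bmod\FF_2$. Differentiating, we find
\[
\phi(\delta_y+\tau\delta_y')\equiv\tau f(y)\,\delta_y'''\mod\FF_3,
\]
which gives the second space.

Next, translate \eqref{eq:frame} to the ruling over $y$. For a section $\sigma$ of $\tN$, the functions $\sigma(\ell_0),\sigma(\ell_1),\sigma(\ell_*),\sigma^{(6)},\dots,\sigma^{(g)}$ are regular along $\Delta$, and
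\[
\sigma^{(5)}=\frac{\sigma(\ell_*)}{\tau},\qquad
\sigma^{(4)}=\frac{\sigma^{(5)}-\sigma(\ell_1)}{3\tau},\qquad
\sigma^{(3)}=\frac{\sigma^{(4)}-\sigma(\ell_0)}{4\tau}.
\]
So if $\rho(\sigma)\neq 0$, the initial form of $\sigma$ is a nonzero constant times $\tau^{-3}\rho(\sigma)\,\mathbf{e}$. Likewise, if $\rho(b)\neq 0$, the initial form of $\sigma_b$ is a nonzero constant times $\tau^{-1}\rho(b)\,\mathbf{e}$. Corollary~\ref{cor:cohomology} now gives the last two spaces.

The direct sum of the spaces \eqref{eq:initial} has dimension $(g-2)(g+4)+27=h^0(N)$. Choose a basis of $H^0(N)$ whose initial forms are a basis of this sum. Evaluate it at the points $(y_i,\epsilon\tau_i)$, with $(y_i,\tau_i)$ general, and rescale each column. The limit is evaluation of the initial forms at $(y_i,\tau_i)$.

For $n=g+4$ this is surjective, because $E_3|_\Delta\cong\O(g+3)^{g-2}$. For $n=g+5$, note that $\mathbf{e}$ spans the subbundle $\O(6)\subset E_3|_\Delta$, whose quotient is $\O(g+4)^{g-3}$. Evaluation on the sections of the quotient is bijective. What remains is evaluation on the $34$-dimensional space of functions
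\[
\tau V_4\oplus V_6\oplus\tau^{-1}V_8\oplus\tau^{-3}V_{12},
\]
and this has maximal rank.
\end{proof}

\subsection{The second limit}
From now on we use the coordinates $(u,\tau)$ of \eqref{eq:cusp}. The equations $f_4,\dots,f_g,f_*$ trivialize $N$ on $X\cap U$, and identify it with the pullback of $N|_C$ under the projection to $\Aff^1_u$. Every section has an expansion
\begin{equation}\label{eq:expansion}
\sigma=\sigma|_C+\tau^2v_2(u)+\tau^3v_3(u)+\cdots
\end{equation}
with coefficients in $N|_C$ and with no term linear in $\tau$. For $\sigma=\sigma_b$ we have $\sigma|_C=0$ and $v_2=b$.

Fix distinct points $\Gamma=\{u_1,\dots,u_n\}$ and arbitrary numbers $\tau_i$. Evaluate at $(u_i,\epsilon\tau_i)$ and divide the sections $\sigma_b$ by $\epsilon^2$. By Corollary~\ref{cor:cohomology}, the limit is
\begin{equation}\label{eq:limit2}
H^0(N|_C)\oplus H^0(A(-4))\longrightarrow N|_\Gamma,\qquad
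(\sigma,b)\longmapsto\big(\sigma(u_i)+\tau_i^2\,b(u_i)\big)_i.
\end{equation}

\begin{proposition}\label{prop:second}
For $g\geq 7$, the map $\ev_n$ is surjective if $n\leq\min\{18,g+7\}$ and injective if $n\geq\max\{18,g+7\}$.
\end{proposition}

\begin{proof}
By \eqref{eq:secondC}, the map \eqref{eq:limit2} is block triangular. One diagonal block consists of three copies of evaluation on the $18$-dimensional space $V_{10}\oplus\tau^2V_6$. The other consists of $g-5$ copies of evaluation on $V_{g+6}$.
\end{proof}

For $n=g+6$ and $g\geq 13$, the first block has a cokernel and the second has a kernel, so the extension \eqref{eq:secondC} matters. Association will convert this case into the following statement.

\begin{lemma}\label{lemma:binary}
For every $d\geq 7$ there are coprime binary forms $F,G$ with $\deg F+\deg G=d+8$ such that the degree $d$ part $W$ of the ideal $(F,G)$ has dimension $d-6$, and the action map $\slt\otimes W\to V_d$ has maximal rank.
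\end{lemma}

\begin{proof}
We first show that, for a form $F$ of degree $e\geq 1$ and for $k\geq 1$,
\begin{equation}\label{eq:jacobian}
\slt\cdot(V_kF)\supset V_{k+1}F_x+V_{k+1}F_z.
\end{equation}
The left side contains $z\partial_x(z^kF)=z^{k+1}F_x$. Put $\alpha=xz^kF_x$ and $\beta=z^{k+1}F_z$. By Euler's formula, the left side also contains
\[
e\,(x\partial_x-z\partial_z)(z^kF)=(e-k)\alpha-(e+k)\beta,\qquad
e\,z\partial_x(xz^{k-1}F)=(e+1)\alpha+\beta.
\]
The determinant of the coefficients is $e(e+k+2)\neq 0$, so it contains $\beta$. Thus it contains $z^{k+1}$ times each partial derivative of $F$. This holds in every coordinate system, and powers of linear forms span $V_{k+1}$, so \eqref{eq:jacobian} follows.

Write $[i]=x^iz^{d-i}$. For $d\leq 9$ we need injectivity, and we take the following forms. The last row uses \eqref{eq:jacobian}.
\[
\begin{array}{c|c|c|l}
d&F&G&\text{basis of }\slt\cdot W\\ \hline
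7&x^7+z^7&x^8&[1],\ [6],\ [7]-[0]\\
8&x^8+z^8&x^3z^5&[1],\ [7],\ [8]-[0],\ [2],\ [3],\ [4]\\
9&x^8+z^8&x^4z^5&[0],\ [1],\ [2],\ [7],\ [8],\ [9],\ [3],\ [4],\ [5]
\end{array}
\]

For $d\geq 10$ we need surjectivity. Take $F=x^9+z^9$ and $G=x^3z^{d-7}(x^3+2z^3)$. They are coprime, and $W=V_{d-9}F\oplus V_1G$ has dimension $d-6$. By \eqref{eq:jacobian} for $F$, the image contains $[i]$ for $i\leq d-8$ and for $i\geq 8$. By \eqref{eq:jacobian} for $G$, it contains
\begin{gather*}
[5]+[2],\qquad [6]+[3],\qquad [7]+[4],\\
(d-7)[6]+2(d-4)[3],\qquad (d-7)[7]+2(d-4)[4].
\end{gather*}
Since $2\leq d-8$ and $d-7\neq 2(d-4)$, it contains $[3],\dots,[7]$ too.
\end{proof}

\begin{proposition}\label{prop:gplus6}
For $g\geq 13$, the map $\ev_{g+6}$ has maximal rank.
\end{proposition}

\begin{proof}
Put $n=g+6$ and $d=g-6$. By \eqref{eq:first}, $H^0(N|_C(-n))=0$. Since $Q(-n)$ is trivial, \eqref{eq:secondC} gives an equivariant exact sequence
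\[
0\longrightarrow V_d^*\xrightarrow{\ \partial\ }\slt\otimes H^1(\O(10-n))\longrightarrow H^1(N|_C(-n))\longrightarrow 0.
\]
Identify $\slt$ with its dual. The transpose of $\partial$ is then a nonzero equivariant map $\slt\otimes V_d\to V_d$. By the Clebsch--Gordan rule, it is a multiple of the action map.

Now identify $\O(-n)$ with $\O(-\Gamma)$. The map $H^0(N|_C)\to N|_\Gamma$ is injective, and its cokernel is
\[
H^1(N|_C(-\Gamma))=\big(\slt\otimes(\CC^\Gamma/V_{10})\big)\big/\partial V_d^*.
\]
The cokernel of \eqref{eq:limit2} is obtained by dividing further by $\slt\otimes\tau^2V_6$. By Lemma~\ref{lemma:goppa}, the space associated to $V_{10}+\tau^2V_6\subset\CC^\Gamma$ is
\[
W=\{f\in V_d:\Phi(fV_6)=0\},\qquad\text{where}\quad
\Phi(h)=\sum_i\frac{\tau_i^2\,h(u_i)}{\gamma'(u_i)}\quad(h\in V_{d+6}).
\]
Hence the cokernel of \eqref{eq:limit2} is dual to the kernel of the action map $\slt\otimes W\to V_d$.

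The $\tau_i$ are arbitrary and $n>d+6$, so $\Phi$ can be any functional on $V_{d+6}$. Take $F,G$ from Lemma~\ref{lemma:binary}. The ring $\CC[x,z]/(F,G)$ is Gorenstein with socle in degree $d+6$. If we choose $\Phi$ with kernel $(F,G)_{d+6}$, it follows that $W=(F,G)_d$. The cokernel of \eqref{eq:limit2} then has dimension
\[
\max\{0,\,3(d-6)-(d+1)\}=\max\{0,\,2g-31\}.
\]
Since $n(g-2)-h^0(N)=2g-31$, the rank is maximal.
\end{proof}

\subsection{The third limit}
When $g\leq 9$ and $g+7<n<18$, the two blocks of \eqref{eq:limit2} exchange roles: the subbundle $A$ has sections to spare, and the quotient $Q$ has too few. The extension cannot help in this direction. We get around this by keeping one more term of \eqref{eq:expansion}.

\begin{lemma}\label{lemma:theta}
There is an equivariant map $\theta\colon A\to Q(-2)$ such that the coefficient of $\tau^3$ in $\sigma_b$ has image $\theta(b)$ in $Q$. Up to a nonzero scalar, it is as follows.
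\begin{enumerate}
\item If $g\geq 7$ and $Z\in\slt$, then the value of $\theta(Z)$ at $u$ is the functional $f\mapsto(Zf)(u)$ on $V_{g-6}$.
\item If $g=6$, then $\theta$ is the evaluation map $V_1\otimes\O(9)\to\O(10)$ on the first summand of $A$, and is zero on the second.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be a local section of $N^\vee$ on $X$ whose restriction to $C$ lies in $Q^\vee$, and let $\sigma$ be a local section of $N'$ on $\tX$. The function $\xi(\sigma)$ vanishes on $\Delta$. By \eqref{eq:conductor}, its class in $\O(-\Delta)/\O(-2\Delta)\cong\O(-2)$ depends only on $\xi|_C$ and $\sigma|_\Delta$. This defines an equivariant map $\theta$. It has the stated property because $\sigma_b/\tau^2$ is a section of $N'$ restricting to $b$.

By the Clebsch--Gordan rule, the maps in (1) and (2) span the space of equivariant maps $A\to Q(-2)$. It remains to see that $\theta\neq 0$. Let $M=s^2+4st+t^2$. Its class $q_2+4q_*$ lies in the fiber of $Q^\vee$ at $o$. Since
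\[
M(s-u,t-u)=M(s,t)-6u(s+t)+6u^2,
\]
translation invariance shows that $\xi=q_2+4q_*-6uq_1+6u^2q_0$ restricts to a section of $Q^\vee$ on $C\cap U$. On the ruling $R$ we have $u=\tau$, and $\xi$ becomes twice
\[
t^6-6\tau\ell_1+6\tau^2\ell_0.
\]
Here $t^6$ annihilates $N'$, whereas $\ell_1$ is nonzero on the fiber of $A$ at $o$. So $\theta\neq 0$.
\end{proof}

\begin{proposition}\label{prop:third}
The map $\ev_n$ is surjective for $(g,n)=(6,15)$, $(7,16)$ and $(8,16)$. The map $\ev_{17}$ is injective for $g=7,8,9$.
\end{proposition}

\begin{proof}
Choose a splitting $N|_C=A\oplus Q$ over $\Aff^1$. Form a basis of $H^0(N)$ from sections $\sigma_b$, lifts of sections $a\in H^0(A)$, and lifts of sections $c\in H^0(Q)$. Evaluate at $(u_i,\epsilon\tau_i)$, with $(u_i,\tau_i)$ general. By \eqref{eq:expansion} and Lemma~\ref{lemma:theta}, the matrix has the shape
\[
\begin{array}{c|ccc}
&c&a&b\\ \hline
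Q&c+O(\epsilon^2)&O(\epsilon^2)&\epsilon^3\tau^3\theta(b)+O(\epsilon^4)\\
A&O(1)&a+O(\epsilon^2)&\epsilon^2\tau^2b+O(\epsilon^3).
\end{array}
\]
Divide the $Q$ rows by $\epsilon$, multiply the $c$ columns by $\epsilon$, and divide the $b$ columns by $\epsilon^2$. The limit is
\begin{equation}\label{eq:limit3}
(c,a,b)\longmapsto\big(c+\tau^3\theta(b),\ a+\tau^2b\big)\big|_\Gamma.
\end{equation}

Suppose first that $g\geq 7$. The second component of \eqref{eq:limit3} is surjective. Its kernel in the variables $(a,b)$ is $\slt\otimes K$, where
\[
K=\{b\in V_6:\tau^2b|_\Gamma\in V_{10}|_\Gamma\},\qquad\dim K=18-n.
\]
Put $d=g-6$ and $e=n-g-8$. The map $H^0(Q)\to Q|_\Gamma$ is injective, and by Lemma~\ref{lemma:goppa} its cokernel is dual to $V_d\otimes V_e$. Thus \eqref{eq:limit3} has the same kernel and cokernel as
\begin{equation}\label{eq:small}
\slt\otimes K\longrightarrow(V_d\otimes V_e)^*,\qquad
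Z\otimes b\longmapsto\big(f\otimes h\mapsto\Psi_b((Zf)h)\big),
\end{equation}
where $\Psi_b$ is the functional on $V_{d+e}=V_{n-14}$ given by
\[
\Psi_b(f)=\sum_i w_i\,b(u_i)f(u_i),\qquad w_i=\frac{\tau_i^3}{\gamma'(u_i)}\neq 0.
\]

We may replace $\tau_i$ by $\eta_i\tau_i$ for any signs $\eta_i=\pm 1$. This leaves $K$ unchanged and replaces $w_i$ by $\eta_iw_i$. For $b,\tilde b\in K$, writing $b_i=b(u_i)$ and $\tilde b_i=\tilde b(u_i)$, we then have
\begin{align}
\Psi_b(1)\Psi_b(t^2)-\Psi_b(t)^2
&=\sum_{i<j}\eta_i\eta_j\,w_iw_j\,b_ib_j\,(u_i-u_j)^2,\label{eq:hankel}\\
\Psi_b(1)\Psi_{\tilde b}(t)-\Psi_{\tilde b}(1)\Psi_b(t)
&=\sum_{i<j}\eta_i\eta_j\,w_iw_j\,(b_i\tilde b_j-b_j\tilde b_i)(u_j-u_i).\label{eq:wedge}
\end{align}
The products $\eta_i\eta_j$ are linearly independent functions of the signs, and a nonzero element of $K$ has at most $6$ zeros. So if $b\neq 0$, some choice of signs makes \eqref{eq:hankel} nonzero. If $b$ and $\tilde b$ are independent, some choice makes \eqref{eq:wedge} nonzero. We now take the cases in turn.

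\begin{enumerate}
\item \emph{The case $n=16$ and $g=7,8$.} Here $\dim K=2$. By \eqref{eq:wedge}, we may assume that the $\Psi_b$ span a plane in $V_2^*$. Suppose that a nonzero $T\in V_d\otimes V_e$ annihilates the image of \eqref{eq:small}. Then the tensors $(Z\otimes 1)T$, for $Z\in\slt$, multiply into a subspace of $V_2$ of dimension at most $1$.

For $g=8$ that subspace is $\slt\cdot T\subset V_2$, which has dimension $2$. For $g=7$ we have $T\in V_1\otimes V_1$. If $T=f\otimes h$, the subspace is $V_1h$. If $T$ has rank two, the tensors $(Z\otimes 1)T$ fill a $3$-dimensional space, and the kernel of multiplication is only a line. Each alternative is a contradiction, so \eqref{eq:small} is surjective.

\item \emph{The case $n=17$ and $g=7,8,9$.} Here $K=\langle b\rangle$. By \eqref{eq:hankel}, we may assume that the pairing $(f,h)\mapsto\Psi_b(fh)$ on $V_1\times V_2$ has rank $2$. Its kernel in $V_1$ is then zero, and its kernel in $V_2$ is a line. Suppose that $Z\otimes b$ is killed by \eqref{eq:small}, with $Z\neq 0$.

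For $g=7$, the nonzero space $ZV_1$ would lie in the first kernel. For $g=8$, the plane $ZV_2$ would lie in the second. For $g=9$, the functional $\Psi_b$ would vanish on $ZV_3$. But if $Z$ is semisimple then $ZV_3=V_3$. If $Z$ is nilpotent then $ZV_3$ consists of the cubics vanishing at one point, and the pairing would have rank at most $1$. So \eqref{eq:small} is injective.

\item \emph{The case $n=15$ and $g=6$.} The second component of \eqref{eq:limit3} now consists of evaluation on two copies of $V_9\oplus\tau^2V_5$ and one copy of $V_{12}\oplus\tau^2V_8$. These spaces have dimensions $16$ and $22$, so that component is surjective. Its kernel contains $V_1\otimes b$ for a nonzero $b\in V_5$, which does not depend on the signs. By Lemma~\ref{lemma:goppa}, the cokernel of $H^0(Q)=V_{12}\to\CC^\Gamma$ is $V_1^*$. The induced map $V_1\otimes b\to V_1^*$ is given by the pairing $(f,h)\mapsto\Psi_b(fh)$. Its determinant is \eqref{eq:hankel}, which we can make nonzero. So \eqref{eq:limit3} is surjective.\qedhere
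\end{enumerate}
\end{proof}

\section{Returning to smooth surfaces}\label{sec:finishing}

\begin{theorem}\label{theorem:normal}
Let $S$ be a general K3 surface of genus $g\neq 4,6$. Then $\ev_n$ has maximal rank for every $n$.
\end{theorem}

\begin{proof}
For $g=3$ and $g=5$ the normal bundle is $\O_S(4)$ and $\O_S(2)^3$ respectively, and the claim is clear. For $g\geq 7$, Theorem~\ref{theorem:smoothing} lets us work on $X$. It is enough to show that $\ev_{n(g)}$ is surjective and $\ev_{n(g)+1}$ is injective. The table records which proposition supplies each fact.
\[
\begin{array}{c|c|c|c}
g&n(g)&\text{surjectivity}&\text{injectivity}\\ \hline
7,\,8&16&\text{\ref{prop:third}}&\text{\ref{prop:third}}\\
9&16&\text{\ref{prop:second}}&\text{\ref{prop:third}}\\
10,\,11,\,12&17,\,18,\,18&\text{\ref{prop:second}}&\text{\ref{prop:second}}\\
13\text{--}15&g+6&\text{\ref{prop:gplus6}}&\text{\ref{prop:second}}\\
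16\text{--}29&g+5&\text{\ref{prop:first}}&\text{\ref{prop:gplus6}}\\
\geq 30&g+4&\text{\ref{prop:first}}&\text{\ref{prop:first}}
\end{array}
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
For $g\neq 4,6$, both parts follow from Theorem~\ref{theorem:normal} and Proposition~\ref{prop:reduction}.

For $g=4$ we have $N_S=\O_S(2)\oplus\O_S(3)$. The summands have $14$ and $29$ independent sections, so $\ev_{14}$ is surjective. On the other hand, $15$ general points of $\P^4$ lie on no quadric.

For $g=6$, the map $\ev_{15}$ is surjective by Proposition~\ref{prop:third} and Theorem~\ref{theorem:smoothing}. Suppose that $16$ general points lay on a member of $\HH_6$. The incidence variety $\mathcal{Z}$ is irreducible, so they would lie on a general member. By Mukai \cite{Muk}, a general K3 surface of genus $6$ is a quadric section of a smooth quintic del Pezzo threefold in $\P^6$. These threefolds form a single $\PGL_7$-orbit with stabilizer $\PGL_2$ \cite{IP,MU}, so they depend on $45$ parameters. A point imposes three conditions on a threefold in $\P^6$, and $3\cdot 16>45$. This is a contradiction.
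\end{proof}

\section{Questions left open}\label{sec:questions}

\begin{question}
How many K3 surfaces of genus $11$ pass through $18$ general points? How many of genus $29$ pass through $34$?
\end{question}

Association suggests a place to look. A general set of $n$ points in $\P^g$ is associated to a set of $n$ points in $\P^{g'}$, where $g'=n-g-2$. The inequality $n\leq n(g)$ can be rewritten in the symmetric form
\[
(g-2)(g'-2)\leq 27.
\]
Thus $18$ points in $\P^{11}$ correspond to $18$ points in $\P^5$, which lie on exactly one K3 surface of genus $5$. Likewise $34$ points in $\P^{29}$ correspond to $34$ points in $\P^3$, which lie on exactly one quartic.

\begin{question}
Is there a geometric relation between the K3 surfaces through a set of points and those through its associated set?
\end{question}

\begin{question}
What happens when the hyperplane class is not primitive? New exceptions occur. A quartic surface re-embedded by quadrics in $\P^9$ lies on a Veronese threefold, and so passes through at most $14$ general points instead of $16$.
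\end{question}

\begin{question}
Our argument relies on the representation theory of $\SL_2$ in characteristic zero. In which positive characteristics does Theorem~\ref{theorem:normal} remain true?
\end{question}

\end{document}
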